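\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Deterministic Connectivity Needs Many Broadcast Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the broadcast congested clique, each vertex of an $n$-vertex graph knows its own neighbors, and in every round it broadcasts one $b$-bit message. With shared randomness, a single round with $b=O(\log^3 n)$ decides whether the graph is connected. Deterministically, $O(\log n/\log\log n)$ rounds of short messages are known to suffice, and one round was recently shown not to. It has remained open whether a constant number of rounds, or even two, is enough.

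We answer this question in the negative. We regard the messages of a round as checks on the rows and columns of the adjacency matrix, and adapt the counting argument that Gopalan et al.\ used to bound the field size of maximally recoverable codes. This leads to two results:
\begin{itemize}
\item Every deterministic $r$-round protocol for connectivity has $r(b+\log n)=\Omega\big(n^{2^{-O(r)}}\big)$. So any constant number of rounds requires messages of polynomial length, and messages of polylogarithmic length require $\Omega(\log\log n)$ rounds. The same holds for bipartiteness and for finding a spanning forest.

\item A round elimination theorem with no error. For any first round, all graphs on $n^{\Omega(1)}$ vertices can be embedded, preserving connectivity, in such a way that the round produces one and the same transcript on all of them.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

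A large graph is often stored by handing each machine the adjacency list of one vertex. The {\em broadcast congested clique}~\cite{BMN11,DKO14} is a basic model of computation on such an input. In each round, every vertex writes one message of $b$ bits on a shared blackboard. Connectivity has been a test problem for this model since Becker et al.~\cite{BMN11} asked whether one round of short messages can decide it, and what further rounds would add.

With shared randomness the problem is understood: one round with $b=O(\log^3 n)$ suffices~\cite{AGM12}, and this length is optimal~\cite{NY19,Yu21}. Every known deterministic protocol pays either in message length or in rounds. Montealegre and Todinca~\cite{MT16} use $r$ rounds with $b=O(n^{1/r}\log n)$. Jurdzi\'nski and Nowicki~\cite{JN17} use $O(\log n/\log\log n)$ rounds with $b=O(\log n)$.

Lower bounds have lagged far behind. Pai and Pemmaraju~\cite{PP20} proved that $\Omega((\log n)/b)$ rounds are needed. Robinson and Tan~\cite{RT26} recently proved that a deterministic protocol with one round needs $b=\Omega(n^{1/3})$. As far as we know, two rounds of polylogarithmic messages had not been ruled out. In this paper we show that {\em no constant number of rounds of $n^{o(1)}$-bit messages decides connectivity deterministically.}

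\subsection{Rounds as local checks}

Two features of connectivity defeat the usual methods.

\begin{itemize}
\item {\bf It is easy for two parties.} If the edges are divided between two players, one of them can send a spanning forest. This takes $O(n\log n)$ bits, and a single broadcast round carries that many.

\item {\bf It is easy on average.} By~\cite{AGM12}, every distribution on graphs admits an efficient one-round protocol with small error. So one cannot eliminate rounds against a fixed hard distribution. The hard graphs must depend on the protocol, and their transcripts must agree exactly at all $n$ vertices.
\end{itemize}

Our starting point is a lower bound from coding theory. Gopalan, Hu, Kopparty, Saraf, Wang and Yekhanin~\cite{GHK17} study arrays with a check on each row, a check on each column, and one global check. They pass to patterns that satisfy all the local checks, namely cycles, which leaves the global check to label a large family of paths. Two paths with the same ends and the same label must intersect. So many paths of one label share a vertex, and fixing that vertex and recursing bounds their number.

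A broadcast round also places one short check on each row and column of an array, the adjacency matrix, although these checks need not be linear. We proceed in three steps, of which the first two follow~\cite{GHK17}.

\begin{enumerate}
\item {\bf Satisfying the local checks.} A vertex can usually hide a change in some of its edges by changing other edges. We use this to push every visible change onto a small set of vertices, whose messages then act as a global check.

\item {\bf Colliding the global check.} We show that a certain intersection pattern must occur among sets with the same label. This pattern yields a {\em switch}: a gadget that can be attached to a vertex or detached from it, without any vertex of the gadget changing its message. Switches let a vertex hide all of its real edges without affecting connectivity.

\item {\bf Cancelling what is left.} A few vertices still send messages that depend on the input. We make these constant too, by running many dummy instances next to the real one.
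\end{enumerate}

The first round is now the same on all inputs, so it can be skipped. The number of vertices shrinks polynomially, and the argument can be repeated $\Omega(\log\log n)$ times.

\subsection{Outline}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:results} states the theorems. Section~\ref{sec:switch} constructs switches. Section~\ref{sec:silence} uses them to make a round constant, and Section~\ref{sec:elim} derives the round lower bound. Section~\ref{sec:open} lists open problems. Appendix~\ref{sec:related} discusses related work, and Appendix~\ref{sec:more} contains two deferred proofs.

\subsection{Notation}
\begin{itemize}
\item $[s]=\{1,\dots,s\}$. Logarithms are to base $2$, and a $k$-set is a set with $k$ elements.
\item Graphs are simple and undirected. The neighborhood of $v$ in $G$ is $N_G(v)$.
\item An edge {\em leaves} a vertex set $L$ if exactly one of its endpoints lies in $L$.
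\item The exponent in $m^{O(1)}$ is an absolute constant.
\end{itemize}

\section{Broadcast protocols}\label{sec:model}

It is convenient to let the first round have its own message length.

\begin{definition}[Protocol]\label{def:protocol}
An $(r,d,b)$-protocol on $n$ vertices takes a graph $G$ on $[n]$ as input and runs for $r$ rounds. In each round every vertex $v$ sends a message that is a function of $N_G(v)$ and of all messages of earlier rounds. Messages have $d\ge1$ bits in the first round and $b\ge1$ bits in each later round. The answer is a function of the transcript. If $d=b$ we speak of an $r$-round protocol of bandwidth $b$.
\end{definition}

The functions are arbitrary and may differ from vertex to vertex. If the answer is only required to be known to some vertex, one more round puts it in the transcript.

\begin{definition}[Sketch]
A sketch of length $d$ on a set $V$ is a family of functions $f_v:2^{V\setminus\{v\}}\to\{0,1\}^d$, one for each $v\in V$. For a graph $G$ on $V$ we call $f_v(N_G(v))$ the message of $v$, and write $f(G)$ for the tuple of all messages.
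\end{definition}

The first round of a protocol is a sketch. The next definition says what it means for a vertex to hide some of its edges by adjusting others.

\begin{definition}[Absorption]\label{def:absorb}
Fix a sketch $f$ of length $d$ and disjoint vertex sets $\{v\}$, $T$, $C$ with $T\ne\emptyset$. We say that $v$ absorbs $T$ into $C$ if there is a map $S:2^T\to2^C$, taking at most $2^{d+1}|T|$ distinct values, such that $f_v(N\cup S(N))$ is the same for all $N\subseteq T$.
\end{definition}

We describe our constructions by listing disjoint sets of abstract vertices. Such sets are {\em placed at random} if they are mapped to the vertices of the sketch by a uniformly random injection. Random placement is only a device for finding a good placement; the protocols remain deterministic. The following fact is proved in Appendix~\ref{sec:more}.

\begin{proposition}\label{prop:absorb}
Fix a sketch of length $d$ and $0<\eps\le1$. Let $\{v\}$, $T$, $C$ be placed at random, where $T\neq\emptyset$ and $|C|\ge 36d|T|^2/\eps^2$. Then $v$ absorbs $T$ into $C$ with probability at least $1-\eps$.
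\end{proposition}

Three familiar messages illustrate the proposition.
\begin{enumerate}
\item If $v$ sends its degree, it drops one neighbor in $C$ for each neighbor in $T$.
\item If $v$ sends its smallest neighbor, it stays adjacent to the smallest vertex of $T\cup C$, which probably lies in $C$.
\item If $v$ sends the sum of labels in $\mathbb{F}_2^d$ assigned to its neighbors, then the labels of $C$ probably span those of $T$.
\end{enumerate}

Absorption alone proves nothing about connectivity. The vertices of $C$ see their edges to $v$ change, so they must absorb in turn. If this process ends in a set shared by everyone, that set may connect the whole graph.

\section{Formal statements of our results}\label{sec:results}

\subsection{A super-constant round lower bound}

Throughout, $K\ge2$ is the absolute integer constant of Theorem~\ref{thm:silence} below.

\begin{theorem}\label{thm:main}
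Let $n\ge2$. Suppose that an $r$-round protocol of bandwidth $b$ on $n$ vertices decides whether the input is connected, or decides whether vertices $1$ and $2$ lie in the same component. Then
\[
r\,(b+\log n+3)>n^{K^{-r}}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
The following hold for deterministic protocols that decide connectivity, decide bipartiteness, or find a spanning forest.
\begin{enumerate}
\item For every fixed $r$, protocols with $r$ rounds need bandwidth $n^{\Omega(1)}$.
\item For every fixed $0<\delta<1$, protocols of bandwidth at most $2^{(\log n)^{1-\delta}}$ need $\Omega(\log\log n)$ rounds.
\end{enumerate}
\end{corollary}

By item 1 and~\cite{MT16}, the optimal bandwidth for connectivity is $n^{\Theta(1)}$ for every constant number of rounds. Item 2 contrasts with the single round that suffices with shared randomness~\cite{AGM12}. It also contrasts with the $O(1)$ deterministic rounds that suffice when a vertex may send different messages to different recipients~\cite{Now21}. We have not optimized $K$, and for $r=1$ the exponent in~\cite{RT26} is better than ours. The new cases are $r\ge2$.

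\subsection{Silencing a round}

Theorem~\ref{thm:main} follows from a statement about a single sketch.

\begin{theorem}\label{thm:silence}
There is an absolute constant $K$ with the following property. Let $m\ge2$, $1\le d\le m$ and $n\ge m^K$, and let $f$ be a sketch of length $d$ on $[n]$. Then there are distinct vertices $p_1,\dots,p_m\in[n]$, called ports, a sketch $\lambda$ of length $d+\lceil\log m\rceil+1$ on $[m]$, and a map $G\mapsto\widehat G$ from graphs on $[m]$ to graphs on $[n]$, such that:
\begin{enumerate}
\item $f(\widehat G)$ is the same for all $G$.
\item $p_ip_j$ is an edge of $\widehat G$ if and only if $ij$ is an edge of $G$. All other edges of $\widehat G$ are determined by $\lambda(G)$, and those at $p_i$ are determined by $\lambda_i(N_G(i))$.
\item $\widehat G$ is connected if and only if $G$ is. Vertices $1$ and $2$ lie in one component of $\widehat G$ if and only if vertices $1$ and $2$ lie in one component of $G$.
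\end{enumerate}
\end{theorem}

Item 2 is what makes the theorem useful for many rounds. The graph $\widehat G$ has far more than $m^2$ auxiliary vertices, but together they know nothing about $G$ beyond the short sketch $\lambda(G)$.

The combinatorial core of the proof is a bound on set families that avoid one intersection pattern. Call a triple $(X,Y,Z)$ of sets, not necessarily distinct, a {\em step at $i$} if
\[
X\cap Z=(X\cap Y)\cup\{i\}\qquad\text{and}\qquad i\notin Y.
\]

\begin{lemma}\label{lem:main}
Let $k\ge1$ and $s\ge k^2$. If no three members of a family $\A$ of $k$-subsets of $[s]$ form a step, then $|\A|\le s^{k/2}$.
\end{lemma}

For fixed even $k$ the exponent is best possible. The unions of $k/2$ pairs from a fixed perfect matching of $[s]$ have even intersections, so they form no step.

\section{Constructing switches}\label{sec:switch}

We first prove Lemma~\ref{lem:main}, and then turn a step into a pair of graphs.

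\subsection{The Main Lemma}

\noindent{\bf High-level idea:} We specify a member of $\A$ one element at a time. If one of the remaining sets meets all the others in the unspecified part, there are only $k$ choices for the next element instead of $s$. This is the observation used for paths in~\cite[Section 4.1]{GHK17}. Here it can fail. But two failures in a row would produce a step, so it applies at least every second time.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
For $I\subseteq[s]$ let $\A_I=\{X\in\A: I\subseteq X\}$. Let $M_j$ be the largest size of $\A_I$ over all $I$ with $|I|=k-j$. We show by induction that $M_j\le s^{j/2}$ for $0\le j\le k$. The case $j=k$ is the lemma.

Clearly $M_0\le1$. If distinct $X,Y\in\A$ shared $k-1$ elements, then $(X,Y,X)$ would be a step. So $M_1\le1$. Now let $j\ge2$ and $|I|=k-j$. There are two cases.

\begin{itemize}
\item {\em Some $X\in\A_I$ meets every member of $\A_I$ outside $I$.} Then $\A_I$ is the union of the $j$ families $\A_{I\cup\{x\}}$ with $x\in X\setminus I$. Since $j\le\sqrt s$, we get $|\A_I|\le jM_{j-1}\le s^{j/2}$.

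\item {\em For every $X\in\A_I$ there is $Y\in\A$ with $X\cap Y=I$.} Fix $i\notin I$ such that $\A_{I\cup\{i\}}$ is nonempty. Pick $X$ in it, with its set $Y$. Every $Z\in\A_{I\cup\{i\}}$ meets $X$ outside $I\cup\{i\}$, since otherwise $(X,Y,Z)$ is a step at $i$. As in the first case, $|\A_{I\cup\{i\}}|\le(j-1)M_{j-2}$. Each member of $\A_I$ has $j$ elements outside $I$, so
\[
|\A_I|=\frac1j\sum_{i\notin I}|\A_{I\cup\{i\}}|\le sM_{j-2}\le s^{j/2}.\qedhere
\]
\end{itemize}
\end{proof}

\begin{corollary}\label{cor:steps}
Let $D\ge1$, and label the $D$-subsets of a finite set $J$ by strings in $\{0,1\}^D$. For all but at most $16D^2$ elements $i\in J$ there is a step at $i$ formed by $D$-subsets with the same label.
\end{corollary}

\begin{proof}
Otherwise let $F$ be a set of $16D^2$ exceptional elements. A step formed by subsets of $F$ is a step at an element of $F$. So by Lemma~\ref{lem:main}, each label appears on at most $(4D)^D$ subsets of $F$. Hence $F$ has at most $(8D)^D$ subsets of size $D$, whereas $\binom{16D^2}{D}\ge(16D)^D$.
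\end{proof}

\subsection{From steps to switches}

\begin{definition}[Switch]\label{def:switch}
Fix a sketch, disjoint vertex sets $\{v\}$, $U$, $B$, and a vertex $c\in U$. A switch for $(v,c)$ on $U$ with base $B$ consists of a set $L$ with $c\in L\subseteq U$ and two graphs $H^0,H^1$ on $\{v\}\cup U\cup B$, all of whose edges have an endpoint in $U$, such that:
\begin{enumerate}
\item Every vertex of $U$ has the same message in $H^0$ and in $H^1$.
\item The vertex $v$ is isolated in $H^0$, and its only neighbor in $H^1$ is $c$.
\item In $H^1$ the only edge that leaves $L$ is $vc$. In $H^0$ at least one edge leaves $L$.
\end{enumerate}
\end{definition}

Thus $L$ is attached either to $v$ or to $B\cup(U\setminus L)$, and never to both. The messages of $v$ and of $B$ are allowed to change.

\begin{lemma}\label{lem:switch}
For $d\ge1$ and $0<\eps\le1$ one can choose the sizes $|U|,|B|\le(2d/\eps)^{O(1)}$ so that the following holds for every sketch of length $d$. If $\{v\}$, $\{c\}$, $U\setminus\{c\}$, $B$ are placed at random, then with probability at least $1-\eps$ there is a switch for $(v,c)$ on $U$ with base $B$.
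\end{lemma}

\noindent{\bf High-level idea:} We hide $vc$ in a large matching. Each endpoint absorbs its matching edge into a private buffer, and the buffers absorb into two small cores, one for each side of the matching. The messages of the cores label the subsets of the matching. Given a step, one core can trade a set of matching edges for new ones, and the other can trade the same set with one edge omitted. The omitted edge is $vc$.

\begin{proof}
Put
\[
\eta=\frac{\eps}{12},\qquad \ell=\Big\lceil\frac{36d}{\eta^2}\Big\rceil,\qquad a=\Big\lceil\frac{36d\ell^2}{\eta^2}\Big\rceil,\qquad D=2ad,\qquad t=\Big\lceil\frac{32D^2}{\eps}\Big\rceil .
\]
Let $|B|=\ell$, and let $U\cup\{v\}$ consist of the following disjoint parts.
\begin{itemize}
\item {\em Terminals} $u_j,v_j$ for $j\in[t]$, where $u_1=c$ and $v_1=v$. We call $u_j$ and $v_j$ partners, and write $\bar w$ for the partner of a terminal $w$.
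\item A {\em buffer} $C_w$ of size $\ell$ for each terminal $w$.
\item Two {\em cores} $A,A'$ of size $a$. The core of each $u_j$ is $A$, and the core of each $v_j$ is $A'$.
\end{itemize}
Let $\mathcal E_i$ be the event that there is a switch for $(v_i,u_i)$ on $(U\cup\{v\})\setminus\{v_i\}$ with base $B$. The placement is uniform, so these $t$ events have the same probability. It therefore suffices to show that the expected number of them that fail is at most $\eps t$.

\medskip\noindent{\bf The labelling.}
Call $j\in[t]$ {\em sound} if the following holds for both $w\in\{u_j,v_j\}$: the vertex $w$ absorbs $\{\bar w\}$ into $C_w$, it also absorbs $\{\bar w\}$ into $B$, and each $z\in C_w$ absorbs $\{w\}$ into the core of $w$. By Proposition~\ref{prop:absorb}, an index is unsound with probability at most $2(\eta+\eta+\ell\cdot\eta/\ell)=\eps/2$.

Fix a placement and let $J$ be the set of sound indices. Terminals and buffers of the other indices remain isolated, and we ignore them below. For each remaining terminal $w$ and each $z\in C_w$, choose sets $P_w^0,P_w^1\subseteq C_w$ and $Q_w^0,Q_w^1\subseteq B$, and subsets $S_z^0,S_z^1$ of the core of $w$, such that
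\begin{align}
f_w(P_w^0)&=f_w(P_w^1\cup\{\bar w\}),\label{eq:P}\\
f_w(Q_w^0)&=f_w(Q_w^1\cup\{\bar w\}),\label{eq:Q}\\
f_z(S_z^0)&=f_z(S_z^1\cup\{w\}).\label{eq:S}
\end{align}
Say that $C_w$ is {\em in state} $e\in\{0,1\}$ if each $z\in P_w^e$ is joined to $S_z^1$ and each $z\in C_w\setminus P_w^e$ is joined to $S_z^0$. A state prescribes only the edges between the buffer and the core. The cores will have no other edges. So the messages of $A$ depend only on the states of the buffers $C_{u_j}$, and those of $A'$ depend only on the states of the buffers $C_{v_j}$.

For $X\subseteq J$, put both buffers of index $j$ in state $1$ if $j\in X$, and in state $0$ otherwise. Label $X$ by the resulting messages of $A\cup A'$, which have $D$ bits in total. We claim that $\mathcal E_i$ holds whenever three $D$-subsets $X,Y,Z$ of $J$ with the same label form a step at $i$. By Corollary~\ref{cor:steps}, the expected number of failing events is then at most $\eps t/2+16D^2\le\eps t$, as required.

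\medskip\noindent{\bf The two graphs.}
Let $(X,Y,Z)$ be such a step, so that
\begin{equation}\label{eq:step}
X\setminus Y=(X\setminus Z)\cup\{i\},\qquad i\in X\cap Z .
\end{equation}
Choose the states and the matching edges as follows.
\[
\begin{array}{c|ccc}
 & C_{u_j}\text{ is in state }1 & C_{v_j}\text{ is in state }1 & u_jv_j\text{ is an edge}\\ \hline
H^1 & j\in X & j\in X & j\in X\setminus Y\\
H^0 & j\in Y & j\in Z & j\in (Y\cup Z)\setminus X
\end{array}
\]
Call a terminal {\em active} if its buffer is in different states in the two graphs. Note that $u_i$ is active and $v_i$ is not.

In each graph, an active terminal is adjacent to its partner exactly when its buffer is in state $1$. Indeed, if its index $j$ lies in $X$, then $j\in X\setminus Y$ by~\eqref{eq:step}, so state $1$ and the matching edge both occur in $H^1$ only. If $j\notin X$, then $j\in(Y\cup Z)\setminus X$, so both occur in $H^0$ only.

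We complete each of the two graphs as follows. For a terminal $w$, let $e=1$ if $w\bar w$ is an edge of that graph, and $e=0$ otherwise. If $w$ is active, join it to $P_w^e$. If $w$ is inactive and $w\ne v_i$, join it to $Q_w^e$. The terminal $v_i$ gets no further edges. Let $L$ consist of the cores, the buffers and the active terminals.

\medskip\noindent{\bf Verification.}
We check item 1 of Definition~\ref{def:switch} for each kind of vertex.
\begin{itemize}
\item The cores keep their messages because $X$, $Y$ and $Z$ have the same label.
\item Active terminals keep theirs by~\eqref{eq:P}, and inactive terminals other than $v_i$ by~\eqref{eq:Q}.
\item If $z\in C_w$ and $w$ is active, then in each graph the neighborhood of $z$ is $S_z^0$ or $S_z^1\cup\{w\}$, so~\eqref{eq:S} applies. If $w$ is inactive, then $z$ has the same neighborhood in both graphs.
\end{itemize}
Item 2 holds because $i\in X\setminus Y$.

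For item 3, the edges that leave $L$ are the matching edges with exactly one active endpoint. By~\eqref{eq:step}, the only such edge of $H^1$ is $u_iv_i$. The three sets have equal size, so~\eqref{eq:step} also gives $|Y\setminus X|=|Z\setminus X|+1$. Hence there is an index $j\in Y\setminus(X\cup Z)$. For this index $u_j$ is active, $v_j$ is inactive, and $u_jv_j$ is an edge of $H^0$.
\end{proof}

\section{Silencing a round}\label{sec:silence}

The proof of Theorem~\ref{thm:silence} has three parts.
\begin{enumerate}
\item Section~\ref{sec:cells} equips each port with switches. After this, only the messages of the base depend on the input.
\item Section~\ref{sec:cancel} makes all messages constant by adding dummy instances.
\item Section~\ref{sec:glue} adds a fixed set of edges so that connectivity is preserved.
\end{enumerate}
Fix $m\ge2$ and $1\le d\le m$. All sizes chosen below depend only on $m$ and $d$, and not on the sketch.

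\subsection{Cells}\label{sec:cells}

Let $h=36dm^2(20m)^2$. A {\em cell} consists of ports $p_1,\dots,p_m$, a set $C_i$ of $h$ vertices for each port $p_i$, and a set $U_c\ni c$ for each $c\in C_1\cup\dots\cup C_m$. The $mh$ sets $U_c$ are pairwise disjoint and contain no port. A cell is used together with a base $B$ disjoint from it. The sizes of $U_c$ and $B$ are those of Lemma~\ref{lem:switch} for $\eps=1/(20mh)$. Let $\nu$ be the number of vertices of a cell. Both $\nu$ and $|B|$ are $m^{O(1)}$.

For a given sketch of length $d$, a cell is {\em good} if, for every $i\in[m]$,
\begin{itemize}
\item $p_i$ absorbs the set of the other ports into $C_i$, and
\item for every $c\in C_i$ there is a switch $(L_c,H_c^0,H_c^1)$ for $(p_i,c)$ on $U_c$ with base $B$.
\end{itemize}
By Proposition~\ref{prop:absorb} and Lemma~\ref{lem:switch}, a cell placed at random with its base fails to be good with probability at most $m\cdot\frac1{20m}+mh\cdot\frac1{20mh}=\frac1{10}$.

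In a good cell, fix the switches and the absorbing maps $S_1,\dots,S_m$ of the ports. To {\em load} the cell with a graph $G$ on $[m]$, copy $G$ onto the ports, and let $N_i$ be the neighborhood of $p_i$ in this copy. Then, for each $i$ and each $c\in C_i$, add the edges of $H_c^1$ if $c\in S_i(N_i)$, and the edges of $H_c^0$ otherwise. We call $(S_1(N_1),\dots,S_m(N_m))$ the {\em signature} of $G$. Loading has two properties.
\begin{itemize}
\item The messages of the vertices of the cell do not depend on $G$. For a port this holds because its neighborhood is $N_i\cup S_i(N_i)$. For the other vertices it is item 1 of Definition~\ref{def:switch}.
\item The signature determines all added edges other than those between ports.
\end{itemize}
At most $2^{\binom m2}$ signatures occur.

\subsection{Cancelling the remaining messages}\label{sec:cancel}

Let $g:\Lambda_1\times\dots\times\Lambda_t\to\Omega$ be a map between finite nonempty sets. Say that $\omega\in\Omega$ {\em covers} $x\in\Lambda_i$ if $g$ takes the value $\omega$ at some point whose $i$-th coordinate is $x$.

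\begin{lemma}\label{lem:cover}
There is an index $i\in[t]$ for which both of the following hold.
\begin{enumerate}
\item If $|\Omega|\le2^t$, then some set of at most $\log|\Lambda_i|+1$ values of $g$ covers all of $\Lambda_i$.
\item If $|\Lambda_j|\le q$ for all $j$ and $|\Omega|\le2^{t/q}$, then a single value of $g$ covers all of $\Lambda_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=|\Omega|^{-1/t}$. We claim that for some $i$, every nonempty subset of $\Lambda_i$ has at least a $\theta$ fraction of its elements covered by a single value. If not, choose a nonempty $\Lambda'_i\subseteq\Lambda_i$ violating this for each $i$. Each value is then taken on less than a $\theta^t=1/|\Omega|$ fraction of $\Lambda'_1\times\dots\times\Lambda'_t$, which is impossible.

In item 1 we have $\theta\ge1/2$, so we can repeatedly cover at least half of the elements not yet covered. In item 2, one value leaves at most a $1-2^{-1/q}<1/q$ fraction of $\Lambda_i$ uncovered, and so it leaves none.
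\end{proof}

We would like to apply item 2 to many cells with a common base, but a cell may have exponentially many signatures. So we first use item 1 to reduce the number of possible effects of a cell to $m^2$.

\begin{lemma}\label{lem:constant}
There is an integer $n_*=m^{O(1)}$ such that the following holds for every sketch $f$ of length $d$ on a set $W$ of $n_*$ vertices. There are a good cell in $W$, with its base in $W$, and a map $G\mapsto G^*$ from graphs on $[m]$ to graphs on $W$, such that:
\begin{enumerate}
\item $f(G^*)$ is the same for all $G$.
\item The edges of $G^*$ with an endpoint in the cell are those obtained by loading it with $G$.
\item The other edges of $G^*$ are determined by the signature of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an integer $t_1=m^{O(1)}$ with
\begin{equation}\label{eq:t1}
2^{t_1}\ge\big(2^{d+1}\cdot2t_1\nu\big)^{|B|}.
\end{equation}
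This is possible because the logarithm of the right side is $|B|(d+2+\log\nu+\log t_1)$. A {\em block} consists of a base $B$ and $2t_1$ disjoint cells that all use this base. The whole construction consists of a set $R$ and $2t_2$ disjoint blocks, where
\[
|R|=36d\,(2t_1\nu)^2(10|B|)^2,\qquad t_2=m^2d\,|R| .
\]
Let $n_*=m^{O(1)}$ be the total number of vertices, and place them at random in $W$.

Call a block {\em good} if at least $t_1$ of its cells are good, and every vertex of its base absorbs the union of its $2t_1$ cells into $R$. The first condition fails with probability at most $1/5$, by Markov's inequality. The second fails with probability at most $1/10$, by Proposition~\ref{prop:absorb}. The expected number of good blocks therefore exceeds $t_2$. Fix a placement with at least $t_2$ good blocks. Keep $t_2$ of them, and keep $t_1$ good cells in each. All blocks and cells that are not kept remain isolated.

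\medskip\noindent{\bf Within a block.}
Consider a kept block with base $B$. Let $\Lambda_1,\dots,\Lambda_{t_1}$ be the sets of signatures that occur in its kept cells. Load these cells with arbitrary graphs. Each $z\in B$ now has a set $N$ of neighbors in the cells. Join $z$ to $S_z(N)\subseteq R$, where $S_z$ is its absorbing map. The messages of all vertices of the block are then independent of the loaded graphs.

Call the resulting set of edges between $B$ and $R$ the {\em output} of the block. It is a function of the $t_1$ signatures. By Definition~\ref{def:absorb} and~\eqref{eq:t1}, it takes at most $2^{t_1}$ values. Item 1 of Lemma~\ref{lem:cover} now gives a {\em distinguished cell} and a set $\Gamma$ of at most $\binom m2+1\le m^2$ attainable outputs with the following property. Every signature of the distinguished cell can be completed, by signatures of the other kept cells, so that the output lies in $\Gamma$.

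\medskip\noindent{\bf Across blocks.}
Let $\Gamma_1,\dots,\Gamma_{t_2}$ be these sets for the kept blocks. The only edges at $R$ are the outputs, so the messages of $R$ define a map
\[
\Gamma_1\times\dots\times\Gamma_{t_2}\to\{0,1\}^{d|R|}.
\]
Apply item 2 of Lemma~\ref{lem:cover} with $q=m^2$. We get a block $i$ and a string $\sigma$ such that every output in $\Gamma_i$ can be completed, by outputs of the other kept blocks, so that $R$ sends $\sigma$.

\medskip\noindent{\bf The graph $G^*$.}
The cell in the statement is the distinguished cell of block $i$. Load it with $G$. Choose signatures for the other kept cells of block $i$ so that its output lies in $\Gamma_i$. Choose outputs for the other kept blocks so that $R$ sends $\sigma$, and choose signatures that attain these outputs. Load each of these other cells with a graph of the chosen signature, and join the bases to $R$ as above. All these choices can be made as functions of the signature of $G$, which gives items 2 and 3. The vertices of $R$ send $\sigma$, and all other messages are constant, which gives item 1.
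\end{proof}

\subsection{Preserving connectivity}\label{sec:glue}

\begin{proof}[Proof of Theorem~\ref{thm:silence}]
Since $m\ge2$, there is an absolute integer $K\ge2$ with $2n_*+2\le m^K$. Choose disjoint sets $W,W'\subseteq[n]\setminus\{1,2\}$ of size $n_*$, and a bijection $u\mapsto u'$ from $W$ to $W'$. We call $u'$ the {\em twin} of $u$. Apply Lemma~\ref{lem:constant} to the sketch on $W$ whose function at $u$ is $N\mapsto f_u(N\cup\{u'\})$. Let $p_i$, $S_i$ and $L_c$ refer to the resulting cell. Let $W_0$ be the set of vertices of $W$ that are not ports of this cell and lie in none of its sets $L_c$.

Let $F$ be the following graph, which does not depend on $G$. It consists of
\begin{itemize}
\item the edges $uu'$ for all $u\in W$;
\item for each $c$, a path through the twins of the vertices of $L_c$;
\item an edge between vertex $2$ and $p_2'$;
\item a path through $p_1'$, the twins of the vertices of $W_0$, and all vertices of $[n]\setminus(W\cup W'\cup\{2\})$, including vertex $1$.
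\end{itemize}
Put $\widehat G=G^*\cup F$.

A vertex $u\in W$ has neighborhood $N_{G^*}(u)\cup\{u'\}$, so its message is constant by Lemma~\ref{lem:constant}. Every other vertex has a fixed neighborhood. This proves item 1.

Let $\lambda_i(N_G(i))$ be the index of $S_i(N_i)$ among the at most $2^{d+1}m$ values of $S_i$. Then $\lambda$ has the stated length, and $\lambda(G)$ determines the signature of $G$. The neighbors of $p_i$ that are not ports form the set $S_i(N_i)\cup\{p_i'\}$. So item 2 follows from Lemma~\ref{lem:constant}.

For item 3, contract each component of $F$ to a node, and discard loops and repeated edges. There is one node for each port and one for each set $L_c$. The node of $p_1$ contains $W_0$ and vertex $1$, and the node of $p_2$ contains vertex $2$. In $G^*$ a port is adjacent only to ports and to vertices $c\in L_c$. So the port nodes induce exactly $G$.

Now consider the node of $L_c$, where $c\in C_i$. If $H_c^1$ is used, its only neighbor is the node of $p_i$. If $H_c^0$ is used, then some edge of $G^*$ leaves $L_c$, and all such edges end in $B\cup(U_c\setminus L_c)\subseteq W_0$. In that case its only neighbor is the node of $p_1$. The contracted graph is therefore $G$ with pendant vertices attached, which proves item 3.
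\end{proof}

\section{Eliminating rounds}\label{sec:elim}

Fix either of the two problems in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:elim}
Let $m\ge2$, $d\le m$ and $n\ge m^K$. If the problem has an $(r,d,b)$-protocol on $n$ vertices, then $r\ge2$, and it has an $(r-1,\;d+b+\lceil\log m\rceil+1,\;b)$-protocol on $m$ vertices.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:silence} to the first round of the given protocol, and let $\tau$ be the common value of $f(\widehat G)$. If $r=1$, the protocol gives the same answer on all graphs $\widehat G$, which contradicts item 3. So $r\ge2$.

On input $G$, the new protocol simulates the given one on $\widehat G$. The transcript $\tau$ of the first round is known in advance. By item 2, vertex $i$ can compute the whole neighborhood of $p_i$ in $\widehat G$. In the first round of the new protocol, it sends $\lambda_i(N_G(i))$ together with the second-round message of $p_i$.

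From then on $\lambda(G)$ is public. By item 2, so is the neighborhood of every vertex of $\widehat G$ that is not a port. Everyone can therefore compute the messages of these vertices, in the second round and in all later rounds. In round $j\ge2$ of the new protocol, vertex $i$ sends the message of $p_i$ in round $j+1$. The new transcript determines the old one, and by item 3 the old answer is correct for $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $n^{K^{-r}}\ge r(b+\log n+3)$, and put $M=\lfloor n^{K^{-r}}\rfloor$. Then $M\ge r(b+\log n+2)\ge2$. Let $n_0=n$, and let $n_j=M^{K^{r-j}}$ for $1\le j\le r$. Thus $n_j\ge n_{j+1}^K$ and $n_{j+1}\ge M$ for $0\le j<r$.

We claim that for $0\le j\le r-1$ there is an $(r-j,d_j,b)$-protocol on $n_j$ vertices with
\[
d_j\le(j+1)(b+\log n+2)\le M .
\]
For $j=0$ this is the given protocol. The step from $j$ to $j+1$ is Lemma~\ref{lem:elim} with $m=n_{j+1}$. For $j=r-1$ we obtain a one-round protocol on at least $M^K$ vertices with messages of at most $M$ bits. This contradicts Lemma~\ref{lem:elim} with $m=M$.
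\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item With polylogarithmic bandwidth, the deterministic round complexity of connectivity now lies between $\Omega(\log\log n)$ and $O(\log n/\log\log n)$. We do not know which is closer to the truth. An embedding like ours, which handles all graphs and keeps their components apart, needs $n\ge m^2$: if the vertices announce their degrees, each port has degree at least $m-1$ even when $G$ is empty. A better bound may require eliminating rounds within a smaller class of graphs.

\item For a fixed number $r$ of rounds, the exponent of the optimal bandwidth lies between $2^{-O(r)}$ and $1/r$. What is it for $r=2$?

\item The vertices of our bases may have very high degree. Is a super-constant number of rounds needed on graphs whose maximum degree is a fixed polynomial in the bandwidth, say $b^2$?

\item Is there a stronger lower bound for computing a minimum spanning forest of a weighted graph?
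\end{enumerate}

\appendix

\section{Related Work}\label{sec:related}

The one-round case of our model is known as distributed graph sketching. For deterministic connectivity, Robinson and Tan~\cite{RT26} proved the lower bound $\Omega(n^{1/3})$, which is the closest earlier result to ours. Holm and Lolck~\cite{HL26} gave the upper bound $n/3+O(\log n)$. Holm et al.~\cite{HKT19} showed that $O(\sqrt n\log n)$ bits suffice with private randomness.

Two features of our construction have precedents in that literature. Nelson and Yu~\cite{NY19} attach many vertices to a small set, whose messages are then too short to matter. In their work on $k$-edge connectivity, Robinson and Tan~\cite{RT25} obtain a simulation without error by choosing, for each vertex, different neighborhoods with the same message. Equations~\eqref{eq:P}--\eqref{eq:S} are pairs of this kind. A one-round lower bound needs just two graphs with the same sketch. To continue to a second round, we need a whole copy of the problem inside one transcript.

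Round elimination was formulated for two parties by Miltersen et al.~\cite{MNSW98}. It was developed for many parties with a blackboard by Alon et al.~\cite{ANRW15}, and by Assadi, Kol and Zhang~\cite{AKZ22}. The latter prove a tradeoff of the same shape as Theorem~\ref{thm:main} for maximal independent sets and matchings. Their bounds hold for randomized protocols, and no such bound is true for connectivity. Lemma~\ref{lem:cover} is a worst-case form of the averaging over many instances that is used in all of these works.

Gopalan et al.~\cite{GHK17} proved that a labelling of the edges of $K_{n,n}$ by $\mathbb F_2^d$ with no simple cycle of sum zero has $d=\Omega(\log^2n)$. Kane, Lovett and Rao~\cite{KLR17} improved this to $\Omega(n)$ using representation theory. Lemma~\ref{lem:main} follows the original counting argument, which is related to the proof of the sunflower lemma~\cite{ER60}. That argument suits our purpose because it can be run for labellings that are not linear.

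Proposition~\ref{prop:absorb} uses hypercontractivity in the manner of Kahn, Kalai and Linial~\cite{KKL88}. Gavinsky et al.~\cite{GKK07} use a similar calculation to show that a dense subset of the cube looks uniform on a few random parities.

\section{More Proofs}\label{sec:more}

For a function $g:2^X\to\mathbb R$ and $J\subseteq X$, let $\widehat g(J)=\E_N\big[g(N)(-1)^{|N\cap J|}\big]$, where $N$ is a uniform subset of $X$. Norms are taken under the same measure. Bonami's inequality~\cite{Bon70} states that for $0<\rho\le1$,
\begin{equation}\label{eq:bonami}
\sum_{J\subseteq X}\rho^{|J|}\,\widehat g(J)^2\le\|g\|_{1+\rho}^2 .
\end{equation}
This is the only external result that our proofs use.

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Condition on the vertex $v$ and on the set $X=T\cup C$. Then $T$ is a uniform subset of $X$ of the prescribed size $t$. Let $\mu$ be a most frequent value of $f_v$ on $2^X$, and let $\alpha\ge2^{-d}$ be its frequency. Put $g(N)=1/\alpha$ if $f_v(N)=\mu$, and $g(N)=0$ otherwise. Then $\widehat g(\emptyset)=1$. For $\rho=1/d$ we have $\|g\|_{1+\rho}=\alpha^{-\rho/(1+\rho)}\le2$, so~\eqref{eq:bonami} gives $\sum_J d^{-|J|}\widehat g(J)^2\le4$.

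Let $\Delta(T)=\sum_{\emptyset\ne J\subseteq T}|\widehat g(J)|$. Put $p=t/|X|$ and $x=p^2d|X|=dt^2/|X|\le\eps^2/36$. Since $\Pr[J\subseteq T]\le p^{|J|}$, the Cauchy--Schwarz inequality gives
\[
\E\,\Delta(T)\le\sum_{J\ne\emptyset}p^{|J|}|\widehat g(J)|
\le2\Big(\sum_{J\ne\emptyset}(p^2d)^{|J|}\Big)^{1/2}
\le2\sqrt{e^x-1}\le2\sqrt{2x}\le\frac\eps2 .
\]
By Markov's inequality, $\Delta(T)\le1/2$ with probability at least $1-\eps$. Fix such a set $T$. For every $N\subseteq T$ and a uniform $S\subseteq C$,
\[
\Pr_S\big[f_v(N\cup S)=\mu\big]=\alpha\sum_{J\subseteq T}\widehat g(J)(-1)^{|N\cap J|}\ge\alpha\,(1-\Delta(T))\ge2^{-d-1}.
\]
Sample $2^{d+1}t$ independent sets $S$. For a given $N$, the probability that none of them yields $\mu$ is at most $e^{-t}<2^{-t}$. So some list of $2^{d+1}t$ sets contains a suitable $S(N)$ for each of the $2^t$ sets $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
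For the two problems of Theorem~\ref{thm:main}, item 1 is immediate. For item 2 we may assume $r\le\log n$. Taking logarithms in the theorem gives $K^{-r}\log n=O((\log n)^{1-\delta})$. So $K^r=\Omega((\log n)^\delta)$, and $r=\Omega(\log\log n)$. The remaining problems follow by reductions that lose at most one round, a constant factor in $n$ and $b$, and an additive $O(\log n)$ in $b$.

Suppose that each vertex learns its incident edges in a spanning forest. In one more round it announces their number. The graph is connected exactly when these numbers sum to $2(n-1)$.

For bipartiteness, let $G$ be a graph on $\lfloor n/2\rfloor$ vertices. Take two copies $u^+,u^-$ of each vertex $u$, and one isolated vertex if $n$ is odd. Join $u^+$ to $w^-$ whenever $u=w$ or $uw$ is an edge of $G$. This graph is bipartite, and it contains a path from $1^+$ to $2^+$ exactly when $1$ and $2$ lie in one component of $G$. Any such path has even length. So after adding the edge $1^+2^+$, the graph is bipartite exactly when $1$ and $2$ lie in different components of $G$. Each vertex of $G$ can simulate its two copies with bandwidth $2b$.
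\end{proof}

\end{document}
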